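\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\til}{\tilde}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Two Generic Modes of Keller--Segel Collapse]
{The Two Generic Modes of Radial Collapse in the Keller--Segel System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-negative radial solutions of
\[
u_t=\Delta u-\nabla\cdot(u\nabla c),\qquad -\Delta c=u
\]
on $\R^d$ with $d\ge3$. Infinitely many mechanisms of finite time
blow-up are known. In 1999 Brenner, Constantin, Kadanoff, Schenkel,
and Venkataramani identified two stable ones: an explicit
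self-similar collapse, and the implosion of a thin shell of positive
mass. We prove that these two account for generic blow-up. The result
holds in every dimension $d\ge 3$, for radial data of any size and
shape, in the sense of measure as well as of category.
\end{abstract}

\section{Introduction}\label{S1}

This paper is about singularities of the parabolic-elliptic
Keller--Segel system
\begin{equation}\label{1.1}
u_t=\Delta u-\nabla\cdot(u\nabla c),\qquad -\Delta c=u
\end{equation}
on $\R^d$, $d\ge3$, where $c$ is the Newtonian potential of $u$. The
system models chemotactic aggregation of cells, and also a cloud of
self-gravitating Brownian particles. The initial datum $u_0$ will
belong to the set $X$ of non-zero, non-negative, radial, bounded,
continuous, integrable functions, with the topology of
$L^1\cap L^\infty$. We denote by $T$ the maximal existence time, write
$r=|x|$, and let
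\[
m(r,t)=\int_0^r u(\rho,t)\rho^{d-1}\,d\rho .
\]
When $T<\infty$, the solution is singular only at the origin, where it
may deposit a point mass. Up to the factor $|\mathbb S^{d-1}|$, this
mass is
\[
M=\lim_{r\to0}\lim_{t\to T}m(r,t).
\]

Blow-up can occur in many ways. There is the explicit self-similar
solution
\begin{equation}\label{1.2}
u_*(x,t)=\frac{4(d-2)\,\big(2d(T-t)+|x|^2\big)}
{\big(2(d-2)(T-t)+|x|^2\big)^2}
\end{equation}
from \cite{BCKSV}, and for $d\le9$ there are infinitely many other
self-similar solutions \cite{BCKSV,HMV2,NWZ}. There are solutions
which are flat on the parabolic scale $\sqrt{T-t}$ when $d=3,4$
\cite{NNZ}, and solutions which blow up faster than self-similar ones
when $d\ge11$ \cite{Se}. Finally, a positive mass can gather in a thin
shell which then falls into the origin. This was discovered formally
by Herrero, Medina, and Vel\'azquez \cite{HMV1}.

Brenner, Constantin, Kadanoff, Schenkel, and Venkataramani
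\cite{BCKSV} explored the radial phase portrait of \eqref{1.1} by
analytical and numerical means. They found two stable modes of
blow-up, namely \eqref{1.2} and the shell. The stability of both has
since been proved. For \eqref{1.2} with $d=3$ this is due to Glogi\'c
and Sch\"orkhuber \cite{GS} (see \cite{CZ} for other dimensions and
profiles, and \cite{LZ} for non-radial perturbations). For the shell
it is due to Collot, Ghoul, Masmoudi, and Nguyen \cite{CGMN}.

These results concern small neighborhoods of particular solutions.
For large data, Giga, Mizoguchi, and Senba \cite{GMS} showed that
blow-up at the rate $(T-t)^{-1}$ is asymptotically self-similar, and
rates and profiles of radially decreasing solutions were studied in
\cite{MS,SW,BZ,CS}. None of these works decides which mechanism is
selected by a typical radial datum, or whether a third stable
mechanism exists. The two theorems below settle this.

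Let us say that a solution with $T<\infty$ is of \emph{type} (A) if
\[
u(x,t)/u_*(x,t)\to1\quad\text{as }(x,t)\to(0,T).
\]
We say that it is of \emph{type} (B) if $M>0$ and, with
$R(t)=\big(\tfrac d2M(T-t)\big)^{1/d}$, we have as $t\to T$
\begin{align*}
(T-t)\sup_{0<r\le\theta R(t)}r^{-d}m(r,t)&\to0\quad\text{ for each }\theta<1,\\
m(\theta R(t),t)&\to M\quad\text{for each }\theta>1.
\end{align*}
In type (B) all of the collapsing mass therefore lies in a single
shell of radius $R(t)$ and thickness $o(R(t))$, whose interior is
hollow.

Our first result holds for almost every member of a 2-parameter family
built from an arbitrary datum.

\begin{theorem}\label{T1}
Let $d\ge3$, $f\in X$, and $m_f(r)=\int_0^rf(\rho)\rho^{d-1}d\rho$.
For almost every $(\lambda,\sigma)\in(0,\infty)^2$, the solution of
\eqref{1.1} with
\begin{equation}\label{1.3}
u_0(x)=\big(\lambda+2\sigma m_f(|x|)\big)f(x)
\end{equation}
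is either global, or of type {\rm(A)}, or of type {\rm(B)}.
\end{theorem}

{\it Remark.} In particular, all other self-similar profiles, flat
blow-up, several shells arriving together, and a shell arriving
together with a self-similar core occur only for a null set of
parameters.
\smallskip

Our second result is the topological counterpart of the first.

\begin{theorem}\label{T2}
Let $d\ge3$. The data leading to type {\rm(A)} form an open subset of
$X$. The data leading to type {\rm(A)} or {\rm(B)} form a $G_\delta$
subset of $X$, which is dense in $\{u_0\in X\,|\,T<\infty\}$.
\end{theorem}

{\it Remark.} We determine the mass and the radius of the shell, but
not its internal viscous profile, which is known for the solutions in
\cite{CGMN}. We also make no claim about non-radial data.
\smallskip

The main point is that two members of \eqref{1.3} have mass functions
which cross at most once. We use this twice. First, it makes a certain
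map from parameters to observables injective. An unstable mode other
than time translation would make the Jacobian of this map diverge, so
such modes exist only on a null set. This leaves two possible limits
on the parabolic scale, the profile of \eqref{1.2} and zero. Second,
it orders the shells of two solutions with the same blow-up time, and
this rules out simultaneous collapses.

Generic blow-up was studied for the semilinear heat equation by
Herrero and Vel\'azquez \cite{HV} in one dimension, and by Matano and
Merle \cite{MM} for radial supercritical problems. We also borrow
several techniques. Differentiating a monotone quantity at almost
every parameter goes back to Struwe \cite{St}, the determinant in
Lemma \ref{L3} to Karlin and McGregor \cite{KM}, and the comparison of
a time derivative with the nonlinearity to Friedman and McLeod
\cite{FM}. Comparison with slightly shifted or rescaled solutions was
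used by Zlato\v s \cite{Z}, and by Du and Matano \cite{DM}, to show
that a borderline behavior occurs for a single parameter.

Section \ref{S2} contains Lemmas \ref{L3}--\ref{L8}. Theorem \ref{T1}
is proved in Section \ref{S3} and Theorem \ref{T2} in Section
\ref{S4}.

\section{Preliminary Lemmas}\label{S2}

Let $w=r^{-d}m$. Then $u=dw+rw_r$, and $w$, viewed as a radial
function on $\R^{d+2}$, solves
\begin{equation}\label{2.1}
w_t=\Delta w+rww_r+dw^2=\Delta w+uw.
\end{equation}
From now on $\Delta$ is the Laplacian on $\R^{d+2}$, unless a
subscript or the context gives another dimension. The linearization of
\eqref{2.1} is
\[
\calL\phi\equiv\phi_t-\Delta\phi-rw\phi_r-(2dw+rw_r)\phi=0 .
\]

We use the standard local theory (see \cite{GMS,SW}). The solution is
smooth and positive for $0<t<T$, and $m_\infty\equiv m(\infty,t)$ is
conserved. It depends smoothly on $u_0$ on compact subintervals of
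$[0,T)$, and $T$ is lower semicontinuous. Equation \eqref{2.1} obeys
the comparison principle. Since $w\le m_\infty r^{-d}$, all
derivatives of $w$ are bounded in terms of $m_\infty$ away from $r=0$
and $t=0$. If $T<\infty$, then $w$ extends smoothly to $t=T$ for $r>0$
and
\begin{equation}\label{2.2}
\sup_r w(r,t)\ge \frac1{d(T-t)} .
\end{equation}
By \eqref{2.1}, $w$ dominates the heat flow of $w(\cdot,0)$. So if
$T<\infty$, then $w(r,T)>0$, and $m(r,t)\to m_\infty$ as $r\to\infty$
uniformly in $t<T$.

We will also use Sturm's theorem in the following form \cite{An,CP}.
\smallskip

\noindent{\bf (Z)} {\it Let $\phi$ be a radial solution of
$\phi_t=\Delta_n\phi+r\beta\phi_r+\gamma\phi$ on
$\overline{B_R}\times[t_0,t_1)$, with $\beta,\gamma$ smooth and
radial, and let $\phi(R,t)\neq0$ for all $t$. Then $\phi(\cdot,t)$ has
finitely many zeros for $t>t_0$, and its number of sign changes is
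non-increasing. For each $t'>t_0$ it has a multiple zero for only
finitely many $t\in[t',t_1)$. A zero at $r=0$ counts as multiple.}
\smallskip

\noindent(The first order term is removed by multiplying $\phi$ by
$\exp\frac12\int_0^r\rho\beta\,d\rho$.) In particular, a radial
solution on $\R^n\times\R$ which vanishes at $r=0$ at all times is
identically zero.

\begin{lemma}\label{L3}
{\rm(i)} Let $w,\til w$ be solutions with existence times $T<\infty$
and $\til T$. If $\til w\ge w$ and $\til w\not\equiv w$ at some time,
then $\til T<T$. If $\til w\ge(1+\delta)w$ at $t=0$ and $\delta>0$ is
small, then $\til T\le T-c\delta$, with $c>0$ depending only on $w$.

{\rm(ii)} Let $a,b$ be bounded radial solutions on
$\R^{d+2}\times[0,t_1]$ of one equation
$\phi_t=\Delta\phi+\beta\phi_r+\gamma\phi$ with bounded radial
coefficients. If their initial values are $r^{-d}m_f$ and
$r^{-d}m_f^2$, then
\[
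\Omega(r_1,r_2,t)\equiv a(r_1,t)b(r_2,t)-a(r_2,t)b(r_1,t)>0
\]
for $0\le r_1<r_2$ and $t>0$.

{\rm(iii)} If $w,\til w$ come from different parameters in
\eqref{1.3}, then $w-\til w$ has at most one zero $r\in[0,\infty)$ at
each positive time.
\end{lemma}

\begin{proof}
(i) By comparison $\til T\le T$. If $\til T=T$, then the strong
maximum principle, applied also in an annulus up to time $T$, gives
$\til w-w\ge\delta'>0$ on the parabolic boundary of some
$B_1\times[t_1,T)$. Since $w_t$ is bounded near this boundary,
$\til w(\cdot,t)\ge w(\cdot,t+c\delta')$ holds there, and hence
inside. So $\til T\le T-c\delta'$, a contradiction. In the second case
$(1+\delta)w$ is a subsolution of \eqref{2.1}, and the same comparison
works with $\delta'$ proportional to $\delta$.

(ii) Regard $\Omega$ as a function on the connected open set
\[
\mathcal C\equiv\{(x_1,x_2)\in\R^{d+2}\times\R^{d+2}\,|\,|x_1|<|x_2|\}.
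\]
It solves the parabolic equation whose spatial operator is the sum of
the given operators in $x_1$ and in $x_2$. It is bounded, vanishes on
$\partial\mathcal C$, and is initially non-negative and not
identically zero. The strong maximum principle applies.

(iii) The initial value of $w$ is $r^{-d}(\lambda m_f+\sigma m_f^2)$.
The difference $w-\til w$ solves an equation as in (ii), with
$\beta=rw$ and $\gamma=d(w+\til w)+r\til w_r$. It therefore equals
$(\lambda-\til\lambda)a+(\sigma-\til\sigma)b$, and two zeros would
contradict $\Omega>0$.
\end{proof}

The next lemma turns a test function into exponential growth.

\begin{lemma}\label{L4}
Let $\mathcal O\subseteq\R^n$ be open and connected, and let
$A=\nu^{-1}\nabla\cdot(\nu\nabla)+\gamma$ with smooth $\nu>0$ and
$\gamma$. Assume
\[
\int(\gamma g^2-|\nabla g|^2)\,\nu>\mu\int g^2\nu
\]
for some Lipschitz $g$ with bounded support which vanishes outside
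$\mathcal O$. Let $A_s$ be the Laplacian plus lower order terms whose
coefficients converge locally uniformly to those of $A$ as
$s\to\infty$. If on each compact subset of $\mathcal O$ we have $Z>0$
and $Z_s=A_sZ$ for large $s$, then $e^{-\mu s}Z\to\infty$ locally
uniformly.
\end{lemma}

\begin{proof}
There is a smooth domain $\mathcal O'\Subset\mathcal O$ on which $A$
has a principal Dirichlet eigenvalue $\mu'>\mu$, with eigenfunction
$h>0$. Fix $\mu''\in(\mu,\mu')$. For $\theta>1$,
\[
A_sh^\theta=h^{\theta-2}\Big[\theta(\theta-1)|\nabla h|^2+o(1)h|\nabla h|
+\big(\theta\mu'-(\theta-1)\gamma+o(1)\big)h^2\Big].
\]
This is at least $\mu''h^\theta$ if $\theta$ is close to $1$ and $s$
is large. By comparison $Z\ge ce^{\mu''s}h^\theta$ on $\mathcal O'$,
and the Harnack inequality finishes the proof.
\end{proof}

We now turn to the parabolic scale. For $T<\infty$ let
\[
\tau=T-t,\qquad s=-\ln\tau,\qquad \xi=r/\sqrt\tau,\qquad W(\xi,s)=\tau w(r,t),
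\]
so that
\begin{equation}\label{2.3}
W_s=\Delta W+\xi(W-\tfrac12)W_\xi+dW^2-W .
\end{equation}
A \emph{profile} is a smooth radial stationary solution $Q\ge0$ of
\eqref{2.3} on $\R^{d+2}$. It is determined by $Q(0)$, and it is
positive unless $Q\equiv0$. The profile of \eqref{1.2} is
$Q_*=4/(2(d-2)+\xi^2)$. The linearization at $Q$ is
\[
L_Q=\Delta+\xi(Q-\tfrac12)\partial_\xi+\xi Q'+2dQ-1 ,
\]
which is symmetric with respect to the weight
$\nu=\exp\int_0^\xi\rho(Q-\frac12)d\rho$. With $\Lambda Q=2Q+\xi Q'$ we
have
\begin{equation}\label{2.4}
L_Q\Lambda Q=\Lambda Q,\qquad
L_QQ'=\Big(\frac12+\frac{d+1}{\xi^2}-Q\Big)Q' .
\end{equation}
The profile equation reads $(\xi^{d+1}\nu Q')'=\xi^{d+1}\nu Q(1-dQ)$.
If $0<Q\le\frac1d$ and $Q\not\equiv\frac1d$, this gives
$Q'\ge c(\xi^{d+1}\nu)^{-1}\to\infty$, which is absurd. Hence
\begin{equation}\label{2.5}
\text{the only profiles with $Q\le\tfrac1d$ are $0$ and $\tfrac1d$.}
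\end{equation}

It is also useful to introduce $v=1/w$ and $P=2v_r/r$. This $P$ is
scale invariant, and it equals $1$ for \eqref{1.2}. A direct
computation from \eqref{2.1} gives
\begin{align}
v_t&=\tfrac r2P_r+\tfrac{d+2}2P-d+\tfrac12r^2wP(1-P),\label{2.6}\\
P_t&=\Delta_{d+4}P+rw(1-2P)P_r+(2w+rw_r)P(1-P),\label{2.7}\\
\calL(w^2)&=\tfrac12r^2w^4P(1-P).\label{2.8}
\end{align}

\begin{lemma}\label{L5}
Let $Q$ be a profile with $\Lambda Q>0$, and let $\mu_1(K)>\mu_2(K)$
be the two largest radial Dirichlet eigenvalues of $L_Q$ in $B_K$.

{\rm(i)} $Q$ is bounded and $\lim_{K\to\infty}\mu_1(K)\ge1$.

{\rm(ii)} If $Q'\le0$, then $Q=Q_*$ or $Q\equiv\frac1d$.

{\rm(iii)} If $Q\ne Q_*$, then $\mu_1(K)+\mu_2(K)>1$ for large $K$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{2.9}
Q<\tfrac12+4\xi^{-2}.
\end{equation}
Consider $\zeta=\rho Q$ as a function of $\rho=\xi^2/4$. Then
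$\zeta_\rho=\frac12\Lambda Q>0$ and
\[
\rho\zeta_{\rho\rho}+\Big(\frac{d-2}2+2\zeta-\rho\Big)\zeta_\rho
+(d-2)\frac{\zeta(\zeta-\frac12)}\rho=0 .
\]
So $\zeta_{\rho\rho}\le-\zeta(\zeta-\frac12)\rho^{-2}$ wherever
$\zeta\ge\max\{\frac12,\frac\rho2\}$. In particular,
$\zeta_{\rho\rho}\le-\frac14$ wherever $\zeta\ge1+\frac\rho2$. If
\eqref{2.9} fails, there is therefore $\rho_0$ with
$\zeta(\rho_0)\ge1+\frac{\rho_0}2$ and $\zeta_\rho(\rho_0)\le\frac12$.
Put $\rho_1=2\zeta(\rho_0)\ge\rho_0+2$. Since
$\zeta\ge\frac{\rho_1}2$ on $[\rho_0,\rho_1]$,
\[
\zeta_\rho(\rho_1)\le\frac12-\frac{(\rho_1-1)(\rho_1-\rho_0)}{4\rho_0}<0,
\]
a contradiction. This proves \eqref{2.9}.

So $Q$ is bounded and $\nu\le C(1+\xi)^4$. For $\xi\ge1$ the interval
$[\xi,\xi+\xi^{-1}]$ contains a point where $|Q'|\le C\xi$, and
Gronwall's inequality then gives $|Q'(\xi)|\le C\xi$. If $Q$ is
eventually monotone, divide the profile equation by $\xi$ and
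integrate. We find that $\int_1^K Q(1-dQ)\xi^{-1}d\xi$ is bounded in
$K$. Thus
\begin{equation}\label{2.10}
\text{if $Q$ is eventually monotone, then }Q(\infty)\in\{0,\tfrac1d\},
\end{equation}
and in that case $\nu$ has Gaussian decay. Below we use the identity
\begin{equation}\label{2.11}
\int\chi h\,L_Q(\chi h)\,\nu=\int\chi^2h\,(L_Qh)\,\nu-\int|\nabla\chi|^2h^2\nu .
\end{equation}

(i) Let $h=\Lambda Q$. As $\int_{B_K}h^2\nu$ grows at most
polynomially, there are $K_j\to\infty$ with
$\int_{B_{2K_j}}h^2\nu\le C\int_{B_{K_j}}h^2\nu$. Take $\chi$ to be a
cutoff between $K_j$ and $2K_j$. Then \eqref{2.4} and \eqref{2.11}
give $\mu_1(2K_j)\ge1-CK_j^{-2}$.

(ii) Here $P=2(1/Q)'/\xi\ge0$. The condition $\Lambda Q>0$ says that
$(\xi^2Q)^{-1}$ decreases and $P<4(\xi^2Q)^{-1}$, so $P$ is bounded.
By \eqref{2.7},
\[
(\pi P')'=-\pi\,(\Lambda Q)P(1-P),\qquad
\pi\equiv\xi^{d+3}\exp\int_0^\xi\rho\big(Q(1-2P)-\tfrac12\big)d\rho,
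\]
and $\pi\to0$ at infinity by \eqref{2.10}. If $P(0)>1$, then $P$
increases and $P'\ge c/\pi$ for $\xi\ge1$. If $0<P(0)<1$, then $P$
decreases, it cannot reach $0$ because $P\ge0$, and $P'\le-c/\pi$ for
$\xi\ge1$. Both contradict the boundedness of $P$. So
$P(0)\in\{0,1\}$ and $P$ is constant. Now \eqref{2.6} gives
$Q\equiv\frac1d$ or $Q=Q_*$.

(iii) By (i) and the monotonicity of $\mu_2$, it suffices to find $K$
with $\mu_2(K)>0$. If $Q\equiv\frac1d$, then $L_Q$ has the
eigenfunctions $1$ and $\xi^2-\frac{2d(d+2)}{d-2}$ with eigenvalues
$1$ and $\frac2d$. We cut them off, using the decay of $\nu$.
Otherwise $Q'$ changes sign, by (ii), \eqref{2.5}, and \eqref{2.10}.
Restrict $Q'$ to two of its nodal intervals. If one of them is
unbounded, cut the restriction off far away, using the Gaussian decay
of $\nu$ in that case. By \eqref{2.4}, \eqref{2.9}, and $d+1\ge4$, the
quadratic form of $L_Q$ is positive on both functions. They live on
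disjoint intervals, so $\mu_2(K)>0$ for large $K$.
\end{proof}

Part (i) of the following lemma is a local version of the main result
of \cite{GMS}. We include its short proof.

\begin{lemma}\label{L6}
Let $T<\infty$.

{\rm(i)} If $W(0,s)$ is bounded as $s\to\infty$, then $W(\cdot,s)$
converges in $C^\infty_{\rm loc}$ to a profile $Q$.

{\rm(ii)} Assume that $\calL a=0$ has a positive radial solution on
some $B_{2r_0}\times[t_0,T)$, $t_0>0$, with
\begin{equation}\label{2.12}
\limsup_{t\to T}\frac{w_t(0,t)}{a(0,t)}>0 .
\end{equation}
Then {\rm(i)} applies, and either $Q\equiv0$ or $\Lambda Q>0$.
\end{lemma}

\begin{proof}
(i) Since $m$ increases in $r$, we have $w\ge2^{-d}w(r,t)$ on
$[r,2r]$. Since $w$ is a supersolution of the heat equation, it
follows that
\[
w(r,t)\le C_K\,w\big(0,t+\min\{r^2,\tfrac\tau2\}\big)
\quad\text{for }r\le K\sqrt\tau .
\]
So $W$ is locally bounded, and its time shifts are precompact in
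$C^\infty_{\rm loc}$.

By scaling, $\Gamma=2w+rw_r-2\tau w_t$ solves $\calL\Gamma=0$, and
$W_s=-\frac\tau2\Gamma$. The function $\Gamma(r,T)=r^{-1}(r^2w)_r$
does not vanish identically, because $r^2w(r,T)$ is positive and tends
to $0$ at infinity. By (Z), $W(0,s)$ is eventually monotone, and so it
converges. Each limit of time shifts of $W$ is thus constant in $s$ at
$\xi=0$. By (Z) its $s$-derivative vanishes identically. Hence it is
the profile with the given value at $0$.

(ii) Let $\calL\phi=0$ in $B_{r_0}\times(t_0,T)$, with $\phi=1$ on the
parabolic boundary. As in Lemma \ref{L3}(i), $a$ is bounded below and
$w_t$ is bounded on this boundary. Hence $a\ge c\phi$ and
$|w_t|\le C\phi$. For every $\psi\neq w_t(r_0,T)$, (Z) shows that
$w_t-\psi\phi$ does not vanish at $r=0$ for $t$ near $T$. Together
with \eqref{2.12} this gives
\begin{equation}\label{2.13}
\frac{w_t(0,t)}{\phi(0,t)}\to\psi_0\in(0,\infty).
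\end{equation}

We claim that $v_t(0,t)\le-c<0$ for $t$ near $T$. This gives
$v(0,t)\ge c\tau$, so that (i) applies. There is $R>r_0$ with
$P(R,T)\ne1$, since otherwise $w(r,T)$ would decay like $r^{-2}$. By
\eqref{2.7} and (Z), for $t$ near $T$ the zeros of $P-1$ in $[0,R]$
are simple and $P(0,t)\neq1$. If $P(0,t)<1$, the claim follows from
\eqref{2.6}.

If $P(0,t)>1$, let $r_1(t)$ be the smaller of $r_0$ and the first zero
of $P-1$. This function is continuous, and $\calL(w^2)\le0$ for
$r<r_1(t)$ by \eqref{2.8}. When $r_1(t)<r_0$, we have $P=1$ and
$P_r\le0$ at $r_1(t)$. Then \eqref{2.6} gives $v_t\le-\frac{d-2}2$
there, that is,
\[
w^2\le\tfrac2{d-2}\,w_t\le C\phi\quad\text{at }r=r_1(t).
\]
When $r_1(t)=r_0$, the bound $w^2\le C\phi$ at $r_1(t)$ is obvious.
The maximum principle now yields $w^2\le C\phi$ for $r\le r_1(t)$. By
\eqref{2.13} we get $w^2\le Cw_t$ at $r=0$, which is the claim.

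Finally, let $Q\not\equiv0$. The functions $\tau^2\phi$ and
$\tau^2w_t=W_s+\frac12(2W+\xi W_\xi)$ solve the same linear equation
in $(\xi,s)$, and the latter converges to $\frac12\Lambda Q$. By
\eqref{2.13} and the Harnack inequality, time shifts of $\tau^2\phi$
converge along a subsequence to a positive solution $\Phi$ on
$\R^{d+2}\times\R$. The solution $\frac12\Lambda Q-\psi_0\Phi$
vanishes at $\xi=0$ for all $s$, and hence everywhere. So
$\Lambda Q>0$.
\end{proof}

Shells live on the larger scale $r\sim\tau^{1/d}$. To study it, put
\[
z=r^d,\qquad y=z/\tau,\qquad \eps=\tau^{1-2/d},
\]
so that $W=m/y$ and $y^{2/d}=\xi^2\eps$. In the variable $z$ the mass
solves the viscous Burgers equation
\begin{equation}\label{2.14}
m_t=d^2z^{2-2/d}m_{zz}+\tfrac d2(m^2)_z .
\end{equation}
For $0\le k<m_\infty$, let $S(k,t)$ be the value of $z$ at which
$m=k$, and define
\[
I(k,t)=\int_0^kS(k',t)\,dk',\qquad J(k,t)=\frac{I(k,t)}\tau-\frac d2k^2 .
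\]
Then $I$ is convex in $k$, and \eqref{2.14} yields
\begin{equation}\label{2.15}
I_t=-\frac d2k^2-d^2\frac{S^{2-2/d}}{S_k}+2d(d-1)\int_0^kS^{1-2/d}dk' .
\end{equation}
Heuristically, $J(k,t)=0$ means that the innermost mass $k$ would
reach the origin exactly at time $T$ under its own attraction. For
$\beta\in[\frac d2,d)$ and $\ell>0$ let
\[
F(\ell,t)=\min_{0\le k<m_\infty}\Big[J(k,t)+\frac\beta2(k-\ell)^2\Big].
\]
The minimum exists because $S\to\infty$ as $k\to m_\infty$. Taking
$k=0$ shows that $F\le\frac\beta2\ell^2$.

\begin{lemma}\label{L7}
The following hold with constants depending only on $d$ and $\beta$.

{\rm(i)} $J(k,t)\ge-Ck^{2-2/d}\eps$. This remains true if $T$ is
replaced in the definition of $\tau$ by any finite $T'\in(t,T]$.

{\rm(ii)} When $\eps(t)\le c\,\ell^{2/d}$, each minimizer $k$ in
$F(\ell,t)$ satisfies $k\le4\ell$. For almost every such $t$,
\begin{equation}\label{2.16}
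F_s(\ell,t)\ge J(k,t)-C\ell^{2-2/d}\eps(t).
\end{equation}
Consequently, for all such $t$ and all $t'\in(t,T)$,
\begin{equation}\label{2.17}
F(\ell,t')\ge F(\ell,t)-C\ell^{2-2/d}\eps(t).
\end{equation}

{\rm(iii)} Let $\delta>0$ be small. Assume that at time $t_0$ we have
$W\le\delta$ at a point with coordinates $y=y_1$ and
$\xi\ge\delta^{-1/2}$. Then $W\le C\delta$ at $y=y_1/8$ for all
$t\in[t_0,T)$.
\end{lemma}

\begin{proof}
(i) We may assume $I(k,t)\le\frac d2k^2\tau$. As long as $I$ stays
below this value, \eqref{2.15} and H\"older's inequality give
$I_t\le-\frac d2k^2+c_1$, where $c_1=Ck^{2-2/d}\eps(t)$. If
$c_1\ge\frac d2k^2$, the claim is trivial. Otherwise $I$ keeps
decreasing at this rate until time $T'$. Since it stays positive,
$I(k,t)\ge(\frac d2k^2-c_1)\tau$.

(ii) At a minimizer,
$\frac\beta2k(k-2\ell)\le-J\le Ck^{2-2/d}\eps$, which gives
$k\le4\ell$ if $c$ is small. If $k>0$, then also
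\begin{equation}\label{2.18}
S/\tau=dk-\beta(k-\ell)\le C\ell,\qquad S_k/\tau\ge d-\beta .
\end{equation}
So by \eqref{2.15},
\[
J_s=J+\tfrac d2k^2+I_t\ge J-d^2S^{2-2/d}/S_k\ge J-C\ell^{2-2/d}\eps .
\]
This is also true if $k=0$, since $J(0,\cdot)\equiv0$. The function
$F$ is locally Lipschitz in $s$, and $F_s=J_s(k,\cdot)$ wherever it is
differentiable. This proves \eqref{2.16}. Since
$\eps=e^{-(1-2/d)s}$, (i) now gives \eqref{2.17}.

(iii) Take $\beta=\frac d2$ and $\ell=y_1/(2d)$, so that
$\eps(t_0)\le C\delta\ell^{2/d}$. The expression minimized in $F$ is
\[
I/\tau-\tfrac d4k^2-\tfrac d2\ell k+\tfrac d4\ell^2 .
\]
At time $t_0$ we have $S\ge y_1\tau$ for $k\ge\delta y_1$, and hence
$I/\tau\ge y_1k-\delta y_1^2$. Also
$\frac d4k^2+\frac d2\ell k\le y_1k$ for $k\le4\ell$. So
$F(\ell,t_0)\ge\frac d4\ell^2-\delta y_1^2$. By \eqref{2.17},
\[
I(k,t)/\tau\ge\tfrac14y_1k-C\delta y_1^2
\]
for all $k$ and all $t\ge t_0$. If $k$ is the value of $m$ at
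$y=y_1/8$, then $I\le kS=\frac18y_1k\tau$. Thus $k\le 8C\delta y_1$,
and $W=8k/y_1$ at that point.
\end{proof}

We can now describe all solutions whose limit on the parabolic scale
is $0$ or $Q_*$.

\begin{lemma}\label{L8}
Let $T<\infty$ and let $W\to Q\in\{0,Q_*\}$ locally uniformly.

{\rm(i)} For each $\eta>0$ there are $K$ and $y_0>0$ such that
$W\le\eta$ when $\xi\ge K$, $y\le y_0$, and $t$ is near $T$. If $Q=0$,
one can take $K=0$.

{\rm(ii)} Assume that $M=0$, or that $w$ is non-increasing in $r$ near
$(0,T)$. Then the solution is of type {\rm(A)}.

{\rm(iii)} If $M>0$, there is a closed set $\calK\subseteq[0,M]$
containing $0$ and $M$, with
\[
\kappa\equiv\inf(\calK\setminus\{0\})>0,
\]
such that $J(k,t)\to\bar J(k)$ for $k\in[0,M)$. Here $\bar J=0$ on
$\calK$, and
\[
\bar J(k)=\tfrac d2(k-k_1)(k_2-k)
\]
on each component $(k_1,k_2)$ of $[0,M]\setminus\calK$.

{\rm(iv)} If $[k_1,k_2]\subseteq\calK$ in {\rm(iii)}, then
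$|m-y/d|\le C\sqrt\eps$ for $t$ near $T$ and $y$ in any compact subset
of $(dk_1,dk_2)$.
\end{lemma}

{\it Remark.} By convexity, $S(k,t)/\tau\to\bar S(k)\equiv
dk+\bar J'(k)$ wherever $\bar J$ is differentiable. In particular
$\bar S=\frac d2\kappa$ on $(0,\kappa)$, so $\kappa$ is the mass of
the innermost shell. By (i), type (B) is equivalent to $Q=0$ and
$\kappa=M$.

\begin{proof}
(i) We may assume $\eta<\frac1d$, so that $\eta/\tau$ is a
supersolution of \eqref{2.1}. Take $\delta\le\eta$ with
$C\delta\le\eta$ in Lemma \ref{L7}(iii). Choose $K\ge\delta^{-1/2}$
and $t_0$ so that $W\le\delta$ for $\xi\in[K,3K]$ and $t\ge t_0$. Let
$y_1$ correspond to $\xi=3K$ at time $t_0$, and put $y_0=y_1/8$. Then
$W\le\eta$ on the parabolic boundary of the region
$\{\xi\ge K,\ y\le y_0,\ t\ge t_0\}$, and hence inside. If $Q=0$, we
can omit the condition $\xi\ge K$.

(ii) Let $\eta=\frac1{4d}$. If $M=0$, there is $r_0$ with
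$m(r_0,t)\le\eta y_0$ for $t$ near $T$. Then $W=m/y\le\eta$ for
$y\ge y_0$ and $r\le r_0$. For $r\ge r_0$ we have $W\to0$ uniformly.
So under either hypothesis,
\[
W\le\eta\quad\text{for all $\xi\ge K$ and all $t$ near $T$.}
\]
By \eqref{2.2} this forces $Q=Q_*$.

Let $w^h(r,t)=h^2w(hr,T+h^2t)$ for $t<0$. As $h\to0$, these solutions
converge locally smoothly in $\{t<0\}$ to $w_*=4/(2(d-2)|t|+r^2)$. To
reach $t=0$ we use a barrier, in the spirit of \cite{GK}. Let
$\theta=(4K)^{-2}$, where we may take $K\ge1$. For small $h$ we have
$w^h\le\eta/|t|$ on $\{r\ge\frac14,\ -\theta\le t<0\}$. Let $\chi$ be
smooth and non-decreasing, with $\chi(\frac14)=0$ and $\chi=1$ on
$[\frac13,\infty)$. Put
\[
\bar w=2\eta/D,\qquad D=|t|+g,\qquad g=\gamma\chi^2 .
\]
Since $\bar w_r\le0$, for small $\gamma\in(0,\theta]$ we have
\[
\bar w_t-\Delta\bar w-r\bar w\bar w_r-d\bar w^2
\ge\frac{2\eta}{D^2}\Big(1+\Delta g-\frac{2g_r^2}D-2d\eta\Big)\ge0 .
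\]
Also $w^h\le\bar w$ at $t=-\theta$, at $r=\frac14$, and for large $r$.
Hence $w^h\le2\eta/\gamma$ for $r\ge\frac13$ and $t\ge-\theta$. By
parabolic estimates, $w^h\to w_*$ with all derivatives on
$\{r^2+|t|=1,\ t\le0\}$. As $u=dw+rw_r$, this gives type (A).

(iii) Let $\calK$ be the set of limits of sequences $k_j$ for which
$J(k_j,t_j)\to0$ with some $t_j\to T$. It is closed and contains $0$.
If $k>M$, then $I(k,t)$ is bounded below near $T$, so
$\calK\subseteq[0,M]$. By (i) with $\eta=\frac1{2d}$, we have
$J\ge\frac d2k^2-o(1)$ for $k\le\eta y_0$. So $\calK$ has no points in
$(0,\eta y_0)$.

We next show that $M\in\calK$. Let $\chi$ be smooth and
non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
Fix $A$, multiply \eqref{2.14} by $\chi(z/L)$ with $L=A(T-t)$, and
integrate over $z>0$ and the time interval $(t,T)$. On this region
$m\le M+o(1)$ as $t\to T$, while $m(\cdot,T)\ge M$. The viscous term
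contributes $O(\tau L^{1-2/d})$. Therefore
\[
\int_0^{A\tau}(M-m(z,t))_+\,dz\le\tfrac d2M^2\tau+o(\tau).
\]
Given $k<M$, choose $A$ with $A(M-k)>\frac d2M^2$. Then
$S(k,t)<A\tau$ for $t$ near $T$, and
\begin{equation}\label{2.19}
I(k,t)=\int_0^{S(k,t)}(k-m)\,dz\le\tfrac d2M^2\tau+o(\tau).
\end{equation}
Letting $k\to M$ and using Lemma \ref{L7}(i), we get $M\in\calK$.

Since $F$ is bounded above, \eqref{2.17} shows that $F(\ell,t)$
converges as $t\to T$. By \eqref{2.16} and Lemma \ref{L7}(i), there
are $t_j\to T$ and minimizers $k_j$ with $J(k_j,t_j)\to0$. Together
with the definition of $\calK$ this gives
\begin{equation}\label{2.20}
\lim_{t\to T}F(\ell,t)=\tfrac\beta2\dist(\ell,\calK)^2 .
\end{equation}
So for each $k\in\calK$ there is $k(t)\to k$ with $J(k(t),t)\to0$ as
$t\to T$. Convexity of $I$ and \eqref{2.19} then give $J(k,t)\to0$ for
$k\in\calK\cap[0,M)$. Convexity also gives $\limsup J\le\bar J$ on
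each component $(k_1,k_2)$. Finally, \eqref{2.20} with
$\ell=\frac12(k_1+k_2)$ yields
$\liminf J(k,t)\ge\frac\beta2(k-k_1)(k_2-k)$, and we let $\beta\to d$.

(iv) Take $\beta=\frac d2$. By \eqref{2.17} and \eqref{2.20},
$F(\ell,t)\le C\eps$ for all $\ell\in[k_1,k_2]$. By Lemma \ref{L7}(i),
the minimizer $k$ satisfies $|k-\ell|\le C\sqrt\eps$, and then
$|S(k,t)/\tau-d\ell|\le C\sqrt\eps$ by \eqref{2.18}. The claim follows
because $m$ is monotone in $y$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

By the comparison principle, $T$ is non-increasing in $\lambda$ and in
$\sigma$. The boundary of $\{T<\infty\}$ is therefore a null set, and
we only consider its interior. All sets of parameters below are
defined by countably many limits of continuous functions, and so are
measurable. The derivatives $a=\partial_\lambda w$ and
$b=\partial_\sigma w$ solve $\calL a=\calL b=0$, with the initial
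values from Lemma \ref{L3}(ii). For parameters in a bounded set and
large integers $N$, let
\[
t_N=\sup\{t<T\,|\,w(0,\cdot)<N\text{ on }[0,t]\}.
\]

\smallskip
{\it Step 1. For almost every parameter, $W$ converges to a profile
$Q$ with $Q\equiv0$ or $\Lambda Q>0$.}

Fix $\sigma$ and an interval $[\lambda_1,\lambda_2]$ on which
$T<\infty$. Each $t_N$ is non-increasing in $\lambda$, so
$\int_{\lambda_1}^{\lambda_2}|\partial_\lambda t_N|\,d\lambda\le
T(\lambda_1,\sigma)$. By Fatou's lemma, for almost every $\lambda$ all
$t_N$ are differentiable and
$\liminf_{N}|\partial_\lambda t_N|<\infty$. Fix such a $\lambda$.

If $w(0,\cdot)$ is bounded, then Lemma \ref{L6}(i) applies with
$Q\equiv0$. Otherwise $t_N<T$ and $t_N\to T$. Since $T$ is lower
semicontinuous, $w(0,t_N)=N$ holds for all nearby $\lambda$ as well.
Differentiating it gives
\[
w_t(0,t_N)/a(0,t_N)=|\partial_\lambda t_N|^{-1}.
\]
So \eqref{2.12} holds, and Lemma \ref{L6}(ii) applies.

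\smallskip
{\it Step 2. For almost every parameter, $Q\in\{0,Q_*\}$.}

Let $E_A$ be the set of parameters in $(0,A)^2$ for which $T\le A$ and
$W\to Q$, where $\Lambda Q>0$, $Q\neq Q_*$, and $\sup Q<AQ(0)$. By
Step 1 and Lemma \ref{L5}(i), it suffices to show $|E_A|=0$ for each
$A$.

Let $G_N$ be the open set of parameters in $(0,A)^2$ with $t_N<T$ and
$w_t(0,t_N)>0$. On it we define the $C^1$ map
\[
\Psi_N(\lambda,\sigma)=\big(t_N,\ N^{-1}w(N^{-1/2},t_N)\big).
\]
If two parameters have the same image, then their solutions agree at
$r=0$ and at $r=N^{-1/2}$ at time $t_N$. So $\Psi_N$ is injective by
Lemma \ref{L3}(iii), and
\begin{equation}\label{3.1}
\int_{\Psi_N^{-1}([0,A]^2)}|\det D\Psi_N|\,d\lambda\,d\sigma\le A^2 .
\end{equation}
We have $\nabla t_N=-(a,b)/w_t$, evaluated at $(0,t_N)$. With $\Omega$
from Lemma \ref{L3}(ii), this gives
\[
|\det D\Psi_N|=\frac{\Omega(0,N^{-1/2},t_N)}{N\,w_t(0,t_N)} .
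\]

Fix a parameter in $E_A$, and let $\alpha=Q(0)>0$. At the times $t_N$
we have $N\tau\to\alpha$ and $\tau^2w_t(0,t_N)\to\alpha$, and the
point $r=N^{-1/2}$ has $\xi\to\alpha^{-1/2}$. So the parameter lies in
$\Psi_N^{-1}([0,A]^2)$ for large $N$.

In the variables $(\xi_1,\xi_2,s)$, the function $Z=\tau^2\Omega$ is a
positive solution of a linear equation on $\mathcal C$. The
coefficients converge to those of $L_Q\otimes1+1\otimes L_Q$. Let
$g_1,g_2$ be the first two radial Dirichlet eigenfunctions of $L_Q$ in
$B_K$, extended by zero. The function
\[
g_1(\xi_1)g_2(\xi_2)-g_1(\xi_2)g_2(\xi_1)
\]
vanishes on $\partial\mathcal C$, and its Rayleigh quotient on
$\mathcal C$ is $\mu_1(K)+\mu_2(K)$. This exceeds $1$ for large $K$ by
Lemma \ref{L5}(iii). Lemma \ref{L4} then shows that
$\tau Z=e^{-s}Z\to\infty$ locally uniformly in $\mathcal C$. Hence
\[
|\det D\Psi_N|=(\alpha^{-2}+o(1))\,\tau Z\to\infty\quad\text{on }E_A .
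\]
Now \eqref{3.1} and Fatou's lemma give $|E_A|=0$.

\smallskip
{\it Step 3. Let $w_1,w_2$ come from different parameters and have the
same $T<\infty$. Assume that $Q_i\in\{0,Q_*\}$ and $M_i>0$ for
$i=1,2$. Then the intervals $[\kappa_1,M_1]$ and $[\kappa_2,M_2]$ are
disjoint, and $Q_1,Q_2$ are not both equal to $Q_*$.}

By Lemma \ref{L3}(i), $w_2-w_1$ changes sign at every time. At $t=0$
this means that $\lambda_2-\lambda_1+(\sigma_2-\sigma_1)m_f$ changes
sign, so the total masses are different. Let $w_2$ have the smaller
one. Then $w_2-w_1\le-c<0$ at some large radius $r_0$, for all $t<T$.
By Lemma \ref{L3}(iii) and (Z), at some time $t_0>0$ the difference
$w_2-w_1$ has exactly one zero, and this zero is simple and lies in
$(0,r_0)$.

These properties persist on $[0,r_0]\times[t_0,T)$ when $w_1$ is
replaced by the rescaled solution
\[
w_1^\mu(r,t)=\mu^{-2}w_1\big(r/\mu,\ T-\tau/\mu^2\big)
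\]
with $\mu$ near $1$. This solution has the same $T$ and $Q_1$, but its
set $\calK$ is $\mu^{d-2}\calK_1$. By (Z), for all $\mu$ near $1$ and
all $t\in[t_0,T)$,
\begin{equation}\label{3.2}
w_2(r,t)<w_1^\mu(r,t),\ r<r_0\quad\Longrightarrow\quad
w_2(\cdot,t)\le w_1^\mu(\cdot,t)\ \text{ on }[r,r_0].
\end{equation}

Suppose that $\bar S_2(k)>\bar S_1(k)$ for some $k<\min\{M_1,M_2\}$.
By \eqref{3.2} we then have $S_2(k',t)\ge S_1(k',t)$ for each
$k'\in[k,M_2)$ and $t$ near $T$. So $M_1\ge M_2$. Since
$\bar J_2(M_2)=0\le\bar J_1(M_2)$, we conclude that
\begin{equation}\label{3.3}
\bar J_2-\bar J_1\text{ is non-decreasing and non-positive on }[k,M_2].
\end{equation}
The same holds with $w_1^\mu$ in place of $w_1$.

We claim that $M_2<\kappa_1$. If not, we may replace $w_1$ by
$w_1^\mu$ with $\mu$ slightly less than $1$ and assume $\kappa_1<M_2$.
If $\bar J_2(\kappa_1)>0=\bar J_1(\kappa_1)$, then
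$\bar S_2(k)>\bar S_1(k)$ for some $k<\kappa_1$, and this contradicts
\eqref{3.3}. So $\kappa_1\in\calK_2$. Applying this to all $w_1^\mu$
shows that $\calK_2$ contains a neighborhood of $\kappa_1$.

For $k$ slightly below $\kappa_1$ we now have
$\bar S_2(k)=dk>\frac d2\kappa_1=\bar S_1(k)$. So \eqref{3.3} applies,
and it gives $\bar J_1=\bar J_2$ on $[\kappa_1,M_2]$. Thus $\calK_1$
and $\calK_2$ both contain some interval
$[\kappa_1,\kappa_1+\delta]$. Moreover, by \eqref{3.2},
\[
D\equiv m_1-m_2\ge0\quad\text{for }y\in[d\kappa_1,d(\kappa_1+\delta)]
\text{ and $t$ near $T$,}
\]
and $D(\cdot,t)$ has finitely many zeros there by (Z).

Let $\bar y$ be the midpoint of this interval, let
$\bar m=\frac12(m_1+m_2)$, and put
\[
\chi=q^3,\qquad q=\big(\varrho(s)^2-(y-\bar y)^2\big)_+ .
\]
By \eqref{2.14},
\[
\frac d{ds}\int D\chi\,dz=\int D\Big[\chi_s+(y-d\bar m)\chi_y
+d^2\eps\,(y^{2-2/d}\chi)_{yy}\Big]dz .
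\]
We have $|y-d\bar m|\le C\sqrt\eps$ by Lemma \ref{L8}(iv), as well as
$|\chi_y|\le Cq^2$ and $(y^{2-2/d}\chi)_{yy}\ge-Cq^2$. Choose
$\varrho$ with $\varrho_s=C_1\sqrt\eps$ and
$\varrho(\infty)=d\delta/4$. Since $\chi_s=6\varrho\varrho_sq^2$, the
bracket is non-negative if $C_1$ and $s$ are large. So
$\int D\chi\,dz$ is eventually positive and non-decreasing. But it is
$O(\tau)$, because the support of $\chi$ has length $O(\tau)$ in $z$.
This contradiction proves $M_2<\kappa_1$.

In particular $\kappa_2<\kappa_1$, and so
$S_2(k,t)<S_1(k,t)$ for $k=\kappa_2/2$ and $t$ near $T$. By
\eqref{3.2} and the strong maximum principle, $W_2-W_1>0$ on each
bounded set of $\xi$ for large $s$. If $Q_1=Q_2=Q_*$, then $W_2-W_1$
tends to $0$ and solves a linear equation whose coefficients converge
to those of $L_{Q_*}$. This contradicts Lemmas \ref{L4} and
\ref{L5}(i).

\smallskip
{\it Step 4. Conclusion.}

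Let $E$ be the set of parameters with $T<\infty$, $Q\in\{0,Q_*\}$, and
$M>0$, for which either $\kappa<M$ or $Q=Q_*$. A family of disjoint
non-degenerate intervals is countable. So Step 3 shows that $E$ meets
each level set of $T$ in a countable set.

Being monotone in both variables, $T$ is differentiable almost
everywhere \cite{CC}. By Lemma \ref{L3}(i), $\partial_\lambda T<0$ at
each point of differentiability. Up to a null set, $E$ is thus a
countable union of measurable sets $E_j$ on which $T$ is Lipschitz
\cite[3.1.8]{Fe} and $\nabla T\ne0$. The coarea formula gives
\[
\int_{E_j}|\nabla T|\,d\lambda\,d\sigma
=\int\mathcal H^1\big(E_j\cap\{T=t\}\big)\,dt=0 .
\]
Hence $|E|=0$.

By Step 2, for almost every parameter with $T<\infty$ we therefore
have either $Q\in\{0,Q_*\}$ and $M=0$, or $Q=0$ and $\kappa=M>0$.
Lemma \ref{L8} and the remark after it give type (A) in the first case
and type (B) in the second. \qed

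\section{Proof of Theorem \ref{T2}}\label{S4}

If $f\in X$ leads to blow-up, then so does \eqref{1.3} for all
$\lambda>1$ and $\sigma>0$. Density therefore follows from Theorem
\ref{T1} by letting $(\lambda,\sigma)\to(1,0)$. Below, tildes refer to
a datum $\til u_0\in X$ close to $u_0$.

Let $u$ be of type (A). Then $w$ is asymptotic to the function $w$
associated with \eqref{1.2}. After rescaling as in Lemma
\ref{L8}(ii), parabolic estimates show that the same is true for
derivatives. So there are $r_0,t_0$ such that $w_t>0$ and $P>0$ on
$[0,r_0]\times[t_0,T]$ minus the point $(0,T)$. The derivatives of
$\til w$ near $r=r_0$ are bounded uniformly in $\til u_0$. Hence there
are $c>0$ and $h\in(0,T-t_0)$ such that, for $\til u_0$ close to
$u_0$, we have $\til w_t\ge c$ and $\til P\ge c$ on
\[
\big([0,r_0]\times\{t_0\}\big)\cup
\big(\{r_0\}\times[t_0,\min\{\til T,T+2h\})\big).
\]
If $\til T>T+h$ and $\til u_0$ is close enough to $u_0$, then
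$\til w(\cdot,t+h)\ge w(\cdot,t)$ on the parabolic boundary of
$B_{r_0}\times[t_0,T)$, and hence inside. This is impossible, so
$\til T\le T+h$. The maximum principle now gives $\til w_t>0$ and
$\til P>0$ on $[0,r_0]\times[t_0,\til T)$.

Lemma \ref{L6}(ii) applies with $a=\til w_t$. The limit $\til Q$ is
non-increasing, and $\til Q(0)\ge\frac1d$ by \eqref{2.2}. So
$\til Q=Q_*$ or $\til Q\equiv\frac1d$ by Lemma \ref{L5}(ii). In the
latter case $\til P\to0$ locally uniformly in $\xi$. By \eqref{2.7},
$\til P$ is then a positive solution of a linear equation in $(\xi,s)$
whose operator converges to
\[
\Delta_{d+4}-(\tfrac12-\tfrac1d)\xi\partial_\xi+\tfrac2d .
\]
This contradicts Lemma \ref{L4} with $\mu=0$ and $g$ a large cutoff.
So $\til Q=Q_*$, and $\til u$ is of type (A) by Lemma \ref{L8}(ii).
This proves the first claim.

For $\delta>0$, let $\mathcal B_\delta$ be the set of data with
$T<\infty$, $Q=0$, and $M-\kappa<\delta$. (Note that $Q=0$ implies
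$M>0$, by Lemma \ref{L8}(ii).) The data of type (B) are exactly those
in $\bigcap_{\delta>0}\mathcal B_\delta$. It remains to show that each
such datum is an interior point of every $\mathcal B_\delta$. So let
$u$ be of type (B), and let $\delta<M/64$.

We first check that $\til T\to T$ as $\til u_0\to u_0$. Let
$k=\frac23M$. For fixed $t$ near $T$ we have $I(k,t)<dk^2(T-t)$, and
the same bound holds for $\til I(k,t)$ when $\til u_0$ is close to
$u_0$. Lemma \ref{L7}(i) with $T'=t+4(T-t)$ then shows that
$\til T<T'$. Together with lower semicontinuity this gives the claim.

Now fix $t_0$ close to $T$, and then take $\til u_0$ close to $u_0$.
At time $t_0$, $\til W$ is as small as we wish for
$y\le y_1\equiv\frac d4M$. Lemma \ref{L7}(iii) and the comparison
principle give
\[
\til W\le\tfrac1{2d}\quad\text{for }y\le y_1/8\text{ and }t\in[t_0,\til T).
\]
So $\til Q=0$ by Lemma \ref{L6}(i) and \eqref{2.5}. Moreover,
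$\til J\ge\frac d2k^2$ for $k\le M/64$, and so $\til\kappa\ge M/64$.

Next take $\beta=\frac d2$ and $\ell=M/2$. By \eqref{2.20},
$\til F(\ell,t_0)$ is as close to $\frac\beta2\ell^2$ as we wish. Then
\eqref{2.17} and \eqref{2.20} show that $\til\calK$ does not meet
$(\frac\delta3,M-\frac\delta3)$. Hence $\til\kappa\ge M-\frac\delta3$.
Finally, choose $r_0$ with $m(r_0,T)<M+\frac\delta3$. The uniform
bound on $\til m_t$ at $r_0$ gives
$\til M\le\til m(r_0,\til T)<M+\frac\delta3$ for $\til u_0$ close to
$u_0$. So $\til u_0\in\mathcal B_\delta$.

If $\mathcal A$ is the open set of data of type (A), then the data of
type (A) or (B) form the set
$\bigcap_{n\ge1}(\mathcal A\cup\operatorname{int}\mathcal B_{1/n})$,
which is a $G_\delta$. \qed

\end{document}
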